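\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\CO{\mathcal{O}}
\newcommand\CP{\mathcal{P}}
\newcommand\CR{\mathcal{R}}
\newcommand\CB{\mathcal{B}}
\newcommand\CX{\mathcal{X}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\fr{\mathfrak{r}}
\newcommand\fw{\mathfrak{w}}
\newcommand\vdelta{\underline{\delta}}
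\newcommand\wh{\widehat}
\DeclareMathOperator{\covol}{covol}

\begin{document}
\title[Goldbach for dense sets of primes in number fields]
{The binary Goldbach problem for dense sets of primes in totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\delta>0$ and let $K$ be a totally real field whose degree is large in terms of $\delta$. We construct an ideal $\fw$ with the following property. If a set $A$ of principal prime ideals has relative density at least $1/2+\delta$ in each reduced class modulo $\fw$, then every even integer of $K$, without exception, is a sum of two generators of ideals in $A$. The constant $1/2$ cannot be lowered. It follows that, in contrast with the rational case, any set of relative density close enough to $1$ represents all even integers of $K$. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

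Let $K$ be a totally real number field of degree $n$ with ring of integers $\CO$, and let $\CP$ be the set of its principal prime ideals. For $A\subset\CP$ we write $A+A$ for the set of sums $\pi+\pi'$ with $(\pi),(\pi')\in A$. An element of $\CO$ is \emph{even} if it lies in every prime ideal of norm $2$. We are interested in conditions under which $A+A$ contains every even element.

Over $\Q$ all known results allow exceptions, even for $A=\CP$. Estermann \cite{Estermann} proved that the exceptional even integers have density zero, and Montgomery and Vaughan \cite{MV} saved a power in their number. Starting from the zero-free half-plane announced by OpenAI \cite{OpenAI}, the exponent has recently been lowered to $7/12$ by Pintz and Alth\"ofer \cite{PA} and to $1/2$ by Li and Liu \cite{LL}. In number fields, the ternary problem was treated by Mitsui \cite{Mitsui}, linear patterns of finite complexity by Kai \cite{Kai}, and bounded gaps by Castillo, Hall, Lemke Oliver, Pollack and Thompson \cite{CHLPT}. For binary problems over $\mathbb F_q[t]$, see Sawin and Shusterman \cite{SS}.

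The relative lower density of $A\subset\CP$ is
$$ \vdelta(A)=\liminf_{X\to\infty}\frac{|\{\fp\in A:N\fp\le X\}|}{|\{\fp\in\CP:N\fp\le X\}|}. $$
For $b$ coprime to an ideal $\fw$, let $\CP(\fw,b)$ be the set of prime ideals having a totally positive generator congruent to $b$ modulo $\fw$. We define $\vdelta(A;\fw,b)$ in the same way, as the lower density of $A\cap\CP(\fw,b)$ in $\CP(\fw,b)$.

For $K=\Q$, Shao \cite{Shao} solved the ternary problem whenever $\vdelta(A)>5/8$; see also \cite{LiPan,Matomaki}. Alsetri and Shao \cite{AS} asked whether some bound $\vdelta(A)\ge\alpha$ with $\alpha<1$ plays the same role in the binary problem. They found that none does, even if a set of exceptions of density zero is permitted. In fields of large degree we obtain the opposite answer, and no exceptions are needed.

\begin{theorem}\label{thm-global}
There is an absolute constant $n_0$ with the following property. For every totally real field $K$ of degree at least $n_0$ there exists $\alpha=\alpha(K)<1$ such that $A+A$ contains every even element of $\CO$ whenever $\vdelta(A)\ge\alpha$.
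\end{theorem}

It is also shown in \cite{AS} that a set of rational primes represents almost all even integers if its density in every reduced residue class is at least $1/2+\delta$. Our main result has the same threshold, with ``all'' in place of ``almost all''.

\begin{theorem}\label{thm-main}
For every $\delta\in(0,1/2)$ there exists $n_0(\delta)$ with the following property. Every totally real field $K$ of degree at least $n_0(\delta)$ has a nonzero ideal $\fw=\fw(K,\delta)$ such that, if $A\subset\CP$ and
$$ \vdelta(A;\fw,b)\ge 1/2+\delta\quad\text{for all $b$ coprime to $\fw$}, $$
then every even $h\in\CO$ can be written in infinitely many ways as $h=\pi+\pi'$ with $(\pi),(\pi')\in A$.
\end{theorem}

\begin{remark}
The constant $1/2$ is best possible, however $\fw$ is chosen; see Proposition \ref{prop-sharp}. Note that no condition is placed on the signs or the sizes of $\pi$ and $\pi'$. So we make no claim about the problem in which both summands must be totally positive. On the other hand, sums and differences are equivalent here, and the case $h=2$ shows that every such $A$ contains infinitely many twin primes $(\pi),(\pi+2)$.
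\end{remark}

The starting point of the proof is that $h\in A+A$ if and only if $uh\in A+A$, for any unit $u$. We may therefore average over $u$. When the primes have norm about $X$, this provides only a power of $\log X$ shifts. The situation resembles the Goldbach--Linnik problem, and from work on that problem \cite{Gallagher,HBP,PR} we take the idea of combining a large deviation estimate for the sparse exponential sum with Vinogradov's bound for the sum over primes. There one gains by using many powers of $2$. Here only one unit is available, and the gain comes from a transference principle in the tradition of Green \cite{Green}, proved by the densification method of Conlon, Fox and Zhao \cite{CFZ}. Its losses are independent of $K$, while the large deviation estimate improves with the degree.

Section \ref{sec2} contains the example for sharpness and the choice of $\fw$. In Section \ref{sec3} we construct a random unit and prove the large deviation estimate. The transference principle is in Section \ref{sec4}, and its Fourier analytic hypothesis is verified for the primes in Section \ref{sec5}. Both theorems are deduced in Section \ref{sec6}.

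\subsection*{Notation}
We embed $K$ in the ring $\R^n$ and call the indices $1\le v\le n$ places. For $x\in\R^n$ put $|x|=\max_v|x_v|$, $Nx=\prod_v|x_v|$ and $e(x)=\exp(2\pi i\sum_v x_v)$. The lattice dual to a fractional ideal $\fa$ is the fractional ideal $\fa^\vee$. We write $U$ for the unit group and $\kappa$ for the residue of $\zeta_K$ at $1$. The functions $\Lambda,\mu,\varphi,\omega$ are the usual ones on ideals.

Throughout, $T\to\infty$, $X=T^n$ and $\eps=1/1000$. \emph{Constants implied by $O(\cdot)$ are absolute.} Those implied by $\ll$ and $\asymp$, and the rate in $o(1)$, may depend on $K$ and on all the parameters fixed before $T$. A quantity is negligible if it is $\ll X^{-10}$. We use freely the prime ideal theorem for ray classes and Mertens' formula
$\prod_{N\fp<z}(1-1/N\fp)\sim e^{-\gamma_0}/(\kappa\log z)$, where $\gamma_0$ is Euler's constant.

\section{Local results}\label{sec2}

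We begin with the obstruction at density $1/2$. It applies, for example, whenever $2$ splits completely in $K$, and there are such totally real fields of every degree.

\begin{proposition}\label{prop-sharp}
Suppose that $K$ embeds in $\Q_2$. For every nonzero ideal $\fw$ there are an even $h\in\CO$ and a set $A\subset\CP$ such that $\vdelta(A;\fw,b)=1/2$ for all $b$ coprime to $\fw$, but $h\notin A+A$.
\end{proposition}

\begin{proof}
Let $\fp_0$ be a prime with completion $\Q_2$, and let $a=2+v_{\fp_0}(\fw)$. Choose $h\in\fw$ with $v_{\fp_0}(h)=a$ which is divisible by $2^{a+1}$ in the completions at the other primes above $2$. Multiplying local norms, we get
\begin{equation}\label{eq-norm}
N_{K/\Q}(x+h)\equiv N_{K/\Q}(x)+2^a\pmod{2^{a+1}}
\end{equation}
for all $x$ coprime to $2$. Let $N^*(x)$ be that one of $\pm Nx$ which is $1$ modulo $4$. It depends only on the ideal $(x)$, and it also satisfies \eqref{eq-norm} since $a\ge2$. Let $A$ consist of the $(\pi)\in\CP$ coprime to $2$ for which $N^*(\pi)$ is congruent modulo $2^{a+1}$ to an integer in $[0,2^a)$. Then $(-\pi)$ and $(h-\pi)$ never both lie in $A$. Moreover $x\mapsto x+h$ permutes the reduced classes modulo $2^{a+1}\fw$ above a given class modulo $\fw$, exchanging those that define $A$ with the others. Hence all the densities equal $1/2$.
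\end{proof}

From now on $n\ge1000$. For an even positive integer $M$, let $U^M$ be the group of $M$th powers of units, and let $\iota(\fq)$ be the order of its image modulo $\fq$. Let $\fw$ be the product of the finitely many primes $\fp$ with $\iota(\fp)=1$. The next lemma is a variant of the convergence of Romanoff's series \cite{Romanoff}.

\begin{lemma}\label{lem-romanoff}
Given $\sigma_0,w>0$, one can choose $M$ so that $\fw$ is divisible by all primes of norm at most $w$ and
$$ \sum_{\fq\ne\CO,\ (\fq,\fw)=1}\frac{\mu^2(\fq)300^{\omega(\fq)}}{\iota(\fq)N\fq}\le\sigma_0. $$
\end{lemma}

\begin{proof}
Let $d(\fp)$ be the exponent of the image of $U$ modulo $\fp$. Let $P_x$ be the set of $\fp$ for which $d(\fp)$ has no prime factor above $x$. We claim that
\begin{equation}\label{eq-smooth}
\prod_{\fp\in P_x}\Big(1+\frac{300}{N\fp}\Big)\ll(\log x)^{600}\qquad(x\ge3).
\end{equation}
The primes with $d(\fp)=d$ divide $u_0^d-1$, where $u_0\ne\pm1$ is a fixed unit, so there are $\ll d$ of them. Their norms are $1$ modulo $d$, and each norm occurs at most $n$ times. Thus their reciprocal norms have sum $\ll(\log 2d)/d$. Put $Y=\exp(\log^2x)$. There are $\ll Y^2$ primes with $d(\fp)\le Y$, and by Mertens' formula their contribution to the product is $\ll(\log Y)^{300}$. By Rankin's trick, the reciprocal norms of the other primes in $P_x$ have sum
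$$ \ll Y^{-1/\log x}\log x\prod_{p\le x}\big(1-p^{-1+1.05/\log x}\big)^{-1}\ll1. $$
This proves \eqref{eq-smooth}.

Take $M=(y!)^j$ with $y\ge\max(w,3)$. If $N\fp\le w$ then $d(\fp)\mid M$, so $\fp\mid\fw$. Suppose that $k\ge0$ and that the prime factors of $\fq$ all lie in $P_{2^{k+1}y}$, but not all in $P_{2^ky}$. Then $\iota(\fq)>2^ky$. These $\fq$ contribute $\ll\sum_{k\ge0}(2^ky)^{-1}(\log 2^{k+1}y)^{600}$ uniformly in $j$, which is at most $\sigma_0/2$ for large $y$. The remaining $\fq$ contribute at most
$$ \prod_{\fp\in P_y,\ d(\fp)\nmid M}(1+300/N\fp)-1, $$
and this tends to $0$ as $j\to\infty$ because the product \eqref{eq-smooth} converges.
\end{proof}

\section{Exponential sums over units}\label{sec3}

Fix $M$ and $\fw$ as in Lemma \ref{lem-romanoff}, and fix a nonzero $h\in\CO$. Let $\fm$ be the product of the primes dividing $h\fw$, so that $(u-1)h\in\fm$ for all $u\in U^M$. We give $\T=\R^n/\fm^\vee$ its Haar probability measure. For a random $u\in U^M$ put
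$$ t=(u-1)h,\qquad G(\alpha)=\E\,e(\alpha t),\qquad p(\fq)=\max_c\PP(u\equiv c\bmod\fq). $$

\begin{proposition}\label{prop-units}
Let $\eta\in(0,1)$ and suppose that $n$ is large in terms of $\eta$ alone. For each large $T$ there is a random $u\in U^M$ with the following properties.
\begin{enumerate}
\item Always $|t|\ll T\exp(-\sqrt{\log T})$.
\item For each fixed $\fq$ we have $p(\fq)\le1/\iota(\fq)+o(1)$. Uniformly in $\fq$ we have $p(\fq)\ll\min(\log 2N\fq,\sqrt{\log T})^{1-n}$.
\item The set $\Omega=\{\alpha\in\T:|G(\alpha)|>\eta\}$ has measure $\ll X^{-1+\eps}$.
\end{enumerate}
\end{proposition}

The unit will be large at $s$ random places, with random sizes. We show in Lemma \ref{lem-seeds} that each $\alpha\in\Omega$ satisfies a constraint at nearly every place and every scale. In Lemma \ref{lem-moment} we show that these constraints nearly determine the digits of $\alpha$. This use of many multipliers of comparable size is in the spirit of Host's proof \cite{Host} of Rudolph's theorem.

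Put $\theta=\eps/5$, choose $s\ge2$ with $(\eta^2/4)^{1/s}\ge1-\theta$, and set $\xi=\eta^2/(4s)$ and $r=\lceil\theta^{-1}\xi^{-2}\rceil$. Our assumption on the degree is
\begin{equation}\label{eq-degree}
n-1\ge\max(sr/\theta,\ 2s^2/\eta^2).
\end{equation}
Let $H$ be a large integer to be chosen later, and let $B=\lceil e^H\rceil$. The positive constants $c_1,C_1,C_2,C_3$ below depend on $K,M,s$, but not on $H$ or $T$.

\begin{lemma}\label{lem-mantissa}
For every set $V$ of $s$ places there are $\zeta_{V,1},\dots,\zeta_{V,B}\in U^M$ whose $v$th coordinates lie in $[e^{-2},e^2]$ and are $c_1/B$-separated, for each $v\in V$.
\end{lemma}

\begin{proof}
The map $u\mapsto(\log u_v)_{v\in V}$ is injective on $U^M$, which has rank $n-1>s$. So the closure of its image is a closed subgroup of $\R^s$ that is not discrete. Its identity component is a nonzero subspace and is open in the subgroup. It therefore contains a nonzero point of the image, and no coordinate of such a point vanishes. Let $y$ be a real multiple of this point with $|y|=1$. Now choose $\zeta_{V,k}$ with image within $\min_v|y_v|/(4B)$ of $ky/B$.
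\end{proof}

Let $\ell=\sqrt{\log T}$ and $J=\lfloor\log T-\ell\rfloor$. For $x\in\R^n$ with $\sum_vx_v=0$, let $u(x)\in U^M$ be the unit for which $x-\log u(x)$ lies in a fixed fundamental parallelepiped of the lattice $\log U^M$. We define $u$ as follows.

Choose independent uniform pairs $z_i=(v_i,j_i)\in\{1,\dots,n-1\}\times\{1,\dots,J\}$ for $1\le i\le s$, and let $V=\{v_1,\dots,v_s\}$. Call $\mathbf z=(z_1,\dots,z_s)$ degenerate if $|V|<s$. Next choose $x_1,\dots,x_{n-1}$ independently. For $v\in V$ take $x_v$ uniform in $[j_i-1,j_i)$, where $i$ is least with $v_i=v$. For $v\notin V$ take $x_v$ uniform in $[-2\ell,-\ell)$. Put $x_n=-\sum_{v<n}x_v$, so that $x_n\le2n\ell$. Finally choose $k$ uniformly in $\{1,\dots,B\}$ and set
$$ u=u(x)\zeta_{V,k}, $$
with $\zeta_{V,k}=1$ in the degenerate case.

Property (1) is clear. Given $V$ and $k$, the point $(x_1,\dots,x_{n-1})$ is uniform in a box with all sides at least $\ell$. This gives the first part of (2). If $u\ne u'$ in $U^M$ are congruent modulo $\fq$, then $N(u/u'-1)\ge N\fq$, and so $|\log u-\log u'|\ge(\log N\fq)/n$. This separation gives the second part.

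For (3), put $g(\mathbf z;\alpha)=0$ if $\mathbf z$ is degenerate, and otherwise
$$ g(\mathbf z;\alpha)=\E_x\big|\E_k\,e\big(\alpha h(u(x)\zeta_{V,k}-1)\big)\big|^2, $$
where $x$ is chosen conditionally on $\mathbf z$. This function lies in $[0,1]$ and is symmetric in the $z_i$. A \emph{seed} is a list of $r$ tuples $(v_2,\dots,v_s)$ of places below $n$. Given a seed, let $\Theta_z(\alpha)$ be the average of $g(z,(v_2,j_2),\dots,(v_s,j_s);\alpha)$ over the tuples in the seed and over all $j_2,\dots,j_s$. Call a set $\mathcal S$ of pairs $(v,j)$ \emph{admissible} if none of its places occurs in the seed and all its $j$ are congruent modulo $H$.

\begin{lemma}\label{lem-seeds}
For each $\alpha\in\Omega$ there are a seed and an admissible set $\mathcal S$ such that $|\mathcal S|\ge(1-4\theta)nJ/H$ and $\Theta_z(\alpha)\ge\xi/2$ for all $z\in\mathcal S$.
\end{lemma}

\begin{proof}
By \eqref{eq-degree}, $\mathbf z$ is degenerate with probability at most $\eta^2/2$. So Cauchy--Schwarz gives $\E_{\mathbf z}\,g\ge\eta^2/2$. Call $z$ active if $\E(g\mid z_1=z)\ge\xi$, and let $a$ be the proportion of active pairs. By symmetry $\E_{\mathbf z}\,g\le a^s+s\xi$. Hence $a^s\ge\eta^2/4$ and $a\ge1-\theta$.

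Choose the tuples of the seed independently and uniformly. For active $z$, Chebyshev's inequality shows that $\Theta_z(\alpha)<\xi/2$ with probability at most $1/(r\xi^2)\le\theta$. So for some seed at least $(1-2\theta)(n-1)J$ pairs have $\Theta_z(\alpha)\ge\xi/2$. Discard those whose place occurs in the seed, of which there are at most $srJ\le\theta(n-1)J$. Then keep the most popular class of $j$ modulo $H$.
\end{proof}

\begin{lemma}\label{lem-moment}
If $H$ is large, and $T$ is large in terms of $H$, then for every seed and every admissible $\mathcal S$ we have
$$ \int_\T\prod_{z\in\mathcal S}\Theta_z(\alpha)\,d\alpha\le(C_3e^{-H})^{|\mathcal S|-n}. $$
\end{lemma}

\begin{proof}
Expand the squares. For each $z\in\mathcal S$ we get an independent choice of $\mathbf z,x,k,k'$, and a difference $D_z=u(x)(\zeta_{V,k}-\zeta_{V,k'})$. The integral is the probability that no $\mathbf z$ is degenerate and $\sum_zD_z=0$. Condition on all the variables other than the $k$'s, and assume that no $\mathbf z$ is degenerate.

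Fix a place $v$ occurring in $\mathcal S$. For $(v,j)\in\mathcal S$ let $d_j$ be the $v$th coordinate of $D_{(v,j)}$. Then $|d_j|\le C_1e^j$, and the $B$ possible values of $d_j$ are $e^{j-H}/C_1$-separated. Since $v$ is not in the seed, every $D_{(v',j')}$ with $v'\ne v$ has $v$th coordinate $\ll e^{-\ell}$. Thus $\sum_zD_z=0$ forces $|\sum_jd_j|\le1$. As the indices $j$ are $H$-separated, it follows that
$$ \Big|\sum_{j'\ge j}d_{j'}\Big|\le C_2e^{j-H}\qquad\text{for all $(v,j)\in\mathcal S$ with $j\ge H$}. $$
Given the $d_{j'}$ with $j'>j$, this inequality holds with probability at most $C_3e^{-H}$. There is at most one $j<H$ for each $v$, and different places involve disjoint sets of variables $k$. The lemma follows on multiplying these probabilities.
\end{proof}

There are $\ll2^{nJ/H}$ choices for a seed and an admissible set. For large $H$, the two lemmas and Markov's inequality show that $\Omega$ has measure
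$$ \ll2^{nJ/H}\big(2C_3e^{-H}/\xi\big)^{(1-4\theta)nJ/H}. $$
Since $nJ\sim\log X$, this is $\ll X^{-1+5\theta}$ if $H$ is large enough. Proposition \ref{prop-units} is proved.

We record a consequence of (2). Let
$$ \CR=\sum_\fq\frac{300^{\omega(\fq)}p(\fq)}{N\fq}, $$
summed over the squarefree $\fq\ne\CO$ coprime to $\fm$ whose prime factors have norm at most $X$. Because $n\ge1000$, the series $\sum\mu^2(\fq)300^{\omega(\fq)}(\log2N\fq)^{1-n}/N\fq$ converges and $(\log X)^{300}\ell^{1-n}\to0$. So dominated convergence and Lemma \ref{lem-romanoff} give
\begin{equation}\label{eq-R}
\CR\le\sigma_0+o(1).
\end{equation}

\section{A transference principle}\label{sec4}

We keep $t,G,\Omega$ from Proposition \ref{prop-units}. Fix a nonzero smooth function $\Psi\ge0$ with compact support in $(0,\infty)^n$. For a function $f$ on $\fm$ put
$$ \E_yf(y)=\frac1Z\sum_{y\in\fm}\Psi(y/T)^2f(y),\qquad Z=\sum_{y\in\fm}\Psi(y/T)^2\asymp X. $$
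All our functions will be bounded by a power of $\log X$. By property (1), translating $y$ by boundedly many copies of $\pm t$ then changes $\E_y$ by $o(1)$. We do this without further comment.

Let $0<\sigma\le1$. We call $\nu_1,\nu_2:\fm\to\R_{\ge0}$ \emph{$\sigma$-pseudorandom} if $\nu_i\ll\log X$ and
\begin{equation}\label{eq-LF}
\Big|\E\,\E_y\prod_{j=1}^k\nu_{i_j}(y+\tau_j)-1\Big|\le\sigma+o(1)
\end{equation}
in the following situation: $k\le8$, $i_j\in\{1,2\}$, the $\tau_j$ are signed sums of a common family of independent copies of $t$, and each $\tau_j-\tau_{j'}$ with $j\ne j'$ contains some copy with coefficient $\pm1$.

\begin{proposition}\label{prop-transference}
Let $D\ge1$ and $f:\fm\to\R$, and put $S_f(\alpha)=\sum_y\Psi(y/T)f(y)e(\alpha y)$. Assume the following.
\begin{enumerate}
\item The functions $\nu_1,\nu_2$ are $\sigma$-pseudorandom, and $|f|\le D(\nu_2+1)$.
\item $\int_\Omega|G|^2|S_f|^2\le(\sigma+o(1))Z$.
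\end{enumerate}
Then for either choice of sign,
$$ \E_y\,\nu_1(y)\big(\E_tf(y\pm t)\big)^2=O\big(D^2(\eta+\sigma^{1/8})\big)+o(1). $$
\end{proposition}

Parseval's identity alone would bound the contribution from outside $\Omega$ only by about $\eta^2\log X$. The following lemma lets us avoid the logarithm. It is a version of the strong linear forms estimate of \cite{CFZ}.

\begin{lemma}\label{lem-CS}
Let $\vartheta(y)$ be either $\nu_2(y)+1$ or $\E_t\nu_2(y+t)+1$, and let $g$ be real with $|g|\le D\vartheta$. Then for $i\in\{1,2\}$,
$$ \Sigma:=\E_y(\nu_i(y)-1)\big(\E_tg(y\pm t)\big)^2=O(D^2\sigma^{1/4})+o(1). $$
\end{lemma}

\begin{proof}
We treat the sign $+$ and omit terms $o(1)$. Write $\Delta=\nu_i-1$. Expanding the square and translating $y$, we have
$$ \Sigma=\E_{y,t,t'}\,\Delta(y-t-t')g(y-t)g(y-t'). $$
Apply Cauchy--Schwarz in $(y,t')$ with the weight $\vartheta(y-t')$. This replaces $t$ by two copies $t_0,t_1$. Apply it again in $(y,t_0,t_1)$ with the weight $\vartheta(y-t_0)\vartheta(y-t_1)$. Both weights have mean $O(1)$ by \eqref{eq-LF}, so
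$$ \Sigma^4=O(D^8)\,\E\prod_{a,b\in\{0,1\}}\Delta(y-t_a-t_b')\prod_{a\in\{0,1\}}\vartheta(y-t_a)\vartheta(y-t_a'). $$
Expand each $\Delta$ and $\vartheta$, using a new copy of $t$ in each $\vartheta$ if necessary. Then \eqref{eq-LF} applies to every term. The main terms cancel, and the expectation is $O(\sigma)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-transference}]
The hypotheses are unchanged when $t$ is replaced by $-t$, so we take the sign $+$. We again omit terms $o(1)$. Put $F(y)=\E_tf(y+t)$ and $F^*(y)=\E_tF(y-t)$. By \eqref{eq-LF} we have $\E_yF^2=O(D^2)$. By Parseval's identity and (2),
$$ \E_y(F^*)^2=\frac1Z\int_\T|G|^4|S_f|^2\le\eta^2\,\E_yF^2+\sigma=O(D^2\eta^2+\sigma). $$
Lemma \ref{lem-CS} with $g=F$ now gives $\E_y(\nu_2+1)(F^*)^2=O(D^2(\eta^2+\sigma^{1/4}))$. Hence
$$ \E_yF^2=\E_yfF^*\le D\big(\E_y(\nu_2+1)\big)^{1/2}\big(\E_y(\nu_2+1)(F^*)^2\big)^{1/2}=O\big(D^2(\eta+\sigma^{1/8})\big). $$
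Lemma \ref{lem-CS} with $g=f$ transfers this bound to $\E_y\nu_1F^2$.
\end{proof}

\section{Exponential sums over primes}\label{sec5}

By a Hecke character we mean a unitary one. If $\chi$ has finite conductor $\fr$, then
\begin{equation}\label{eq-hecke}
\chi((x))=\psi(x)x^{i\tau},\qquad x^{i\tau}=\prod_vx_v^{i\tau_v},
\end{equation}
for totally positive $x$, where $\psi$ is a primitive character modulo $\fr$ and $\tau\in\R^n$. The twists $\chi N^{i\xi}$, $\xi\in\R$, count as distinct characters. We need two known facts about zeros, in which $c>0$ depends only on $K$.

\begin{itemize}
\item (Coleman \cite{Coleman}.) Let $V=20+|\tau|$. Unless $\chi$ is real, $L(\rho,\chi)\ne0$ for real $\rho$ with
$$ 1-\frac{c}{\max\big(\log2N\fr,\ (\log V)^{2/3}(\log\log V)^{1/3}\big)}\le\rho<1. $$
Applied to the twists of $\chi$, this is the Vinogradov--Korobov zero-free region.
\item (Landau--Page; see \cite[Theorem 1.9]{Weiss}.) The $L$-functions of the real characters with finite conductor dividing $\fr$ have between them at most one zero in $[1-c/\log2N\fr,1)$.
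\end{itemize}

Put $R=\exp((\log X)^{1/10})$. Call $X$ \emph{good} if no real character with $N\fr\le R$ has a real zero exceeding $1-(\log X)^{-3/4}$. There are arbitrarily large good $X$. Otherwise, for large $X$, the second fact would show that one and the same zero is responsible for $X,X^2,X^4,\dots$, which is impossible.

Let $c_0=\kappa\varphi(\fm)/N\fm$, let $b$ be coprime to $\fm$, and define
$$ S(\alpha)=\sum_{x\equiv b\bmod\fm}\Psi(x/T)\big(c_0\Lambda(x)-1\big)e(\alpha(x-b)). $$

\begin{proposition}\label{prop-primes}
As $X\to\infty$ through good values, $\int_\Omega|G|^2|S|^2\le(\sigma_0+o(1))Z$.
\end{proposition}

The methods are classical, but we need exponents that do not depend on $n$, so we give the proofs. For $\gamma\in K/\fm^\vee$ let $\fq(\gamma)=\{k\in\CO:k\gamma\in\fm^\vee\}$. Put
$$ Q=X^{1/100},\qquad\CB=\Big\{\beta\in\R^n:\prod_v(1+T|\beta_v|)\le Q\Big\}. $$
The major arcs consist of the points $\gamma+\beta$ with $N\fq(\gamma)\le Q$ and $\beta\in\CB$. We shall use Vaughan's identity \cite{Vaughan} for ideals, with both cutoffs at norm $X^{1/5}$. On ideals of norm $\asymp X$ it writes $\Lambda$ as a sum of convolutions of two kinds. Those of Type I are $a*1$ and $a*\log N$, where $|a|\le\log X$ and $a$ is supported on norms at most $X^{2/5}$. The one of Type II is $a*a'$, where both factors are supported on norms above $X^{1/5}$, $|a|\le\Lambda$, and $|a'|$ is at most the divisor function.

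\begin{lemma}\label{lem-minor}
For large $T$ we have $|S(\alpha)|\le X^{1-\eps}$ outside the major arcs.
\end{lemma}

\begin{proof}
Suppose that $|S(\alpha)|>X^{1-\eps}$. Detect the congruence by additive characters. After changing $\alpha$ by an element of $\fm^\vee$, the corresponding sum over all $x\in\CO$ also exceeds $X^{1-\eps}$ in size. Apply Vaughan's identity, regarding the constant $1$ as another term of Type I. In each factorization of $(x)$, let $\fd$ be the argument of $a$ in Type I, and the factor of smaller norm in Type II. Restrict $\fd$ to one ideal class and one dyadic range, at the cost of a factor $\ll\log X$. We can then write $\fd=k\fa^{-1}$ and $x=km$, where $\fa$ is one of finitely many fixed ideals, $k\in\fa$, $m\in\fa^{-1}$, and $|k_v|\asymp Y$ for all $v$. Here $1\ll Y\ll T^{1/2}$.

Let $\fb=(\fa^{-1})^\vee$. In Type I, Poisson summation shows that the sum over $m$ is negligible unless
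\begin{equation}\label{eq-bohr}
|\alpha k-l|\ll T^{\eps-1}Y\quad\text{for some $l\in\fb$}.
\end{equation}
In Type II we first apply Cauchy--Schwarz in $m$, and the same condition appears for a difference $k-k'$. In that case $Y^n\gg X^{1/5}$, so the diagonal is too small to matter. Either way, there are $\gg Y^nX^{-3\eps}$ nonzero $k\in\fa$ with $|k|\ll Y$ satisfying \eqref{eq-bohr}. If $Y\ge T^{1/5}$, cut this range into $\ll X^{2\eps}$ cubes of side $YT^{-2\eps}$ and take differences in the most popular one. In all cases we obtain $\gg Y^nX^{-5\eps}$ nonzero solutions of \eqref{eq-bohr} with $|k|\ll\min(Y,T^{1/2-2\eps})$.

For two such solutions, $kl'-k'l$ lies in the fixed lattice $\fa\fb$ and has size $\ll T^{-\eps}$, so it vanishes. Thus $\gamma=l/k$ is the same for all of them. Put $\beta=\alpha-\gamma$. The solutions lie in the ideal $\fc=\{k\in\fa:k\gamma\in\fb\}$, which has norm $\gg N\fq(\gamma)$. They also lie in the box $|k_v|\ll T^\eps Y/(1+T|\beta_v|)$. A symmetric box of volume $\mathcal V$ contains $\ll\mathcal V/N\fc$ nonzero elements of $\fc$, because every nonzero element of $\fc$ has norm at least $N\fc$. Comparing the two counts gives
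$$ N\fq(\gamma)\prod_v(1+T|\beta_v|)\ll X^{6\eps}, $$
so $\alpha$ lies on the major arcs.
\end{proof}

Fix a smooth $\Phi$ with compact support in $(0,\infty)$ such that $\Phi(Nx)=1$ on the support of $\Psi$, and put
$$ P(\chi)=\sum_\fa\big(\Lambda(\fa)-\kappa^{-1}\big)\chi(\fa)\Phi(N\fa/X). $$
Call a primitive $\chi$ \emph{small} if $N\fr$ and $\prod_v(1+|\tau_v|)$ are both at most $X^{1/80}$. Call a set of characters \emph{spaced} if it never contains both $\chi$ and $\chi N^{i\xi}$ with $0<|\xi|<1$.

\begin{lemma}\label{lem-characters}
If $\CX$ is a spaced set of small characters, then $\sum_{\chi\in\CX}|P(\chi)|\ll X(\log X)^4$. If $X$ is good, $\chi$ is small and $N\fr\le R$, then $P(\chi)\ll X\exp(-(\log X)^{1/5})$.
\end{lemma}

\begin{proof}
Let $\chi,\chi'$ be small, let $X^{1/5}\ll Y\ll X$, and let $\Phi_1$ be a fixed smooth function with compact support in $(0,\infty)$. Then
\begin{equation}\label{eq-smoothsum}
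\sum_\fa\chi(\fa)\overline{\chi'(\fa)}\,\Phi_1(N\fa/Y)
\end{equation}
is negligible, apart from a polar term $\ll Y(1+|\xi|)^{-2}$ when $\chi=\chi'N^{i\xi}$. Indeed, passing to the primitive character by M\"obius inversion shortens the sum by a factor at most $X^{1/40}$. The analytic conductor is $\ll X^{1/20}$, so we may move the contour far to the left and use the functional equation.

Since $|\CX|\ll X^{1/10}$, duality and \eqref{eq-smoothsum} give the large sieve inequality
$$ \sum_{\chi\in\CX}\Big|\sum_{N\fa\asymp Y}a(\fa)\chi(\fa)\Big|^2\ll Y\sum_{N\fa\asymp Y}|a(\fa)|^2. $$
Now apply Vaughan's identity. By \eqref{eq-smoothsum} with $\chi'=1$, the terms of Type I and the term $\kappa^{-1}$ contribute $\ll X(\log X)^3$ to $\sum|P(\chi)|$. In Type II, split into $\ll\log X$ dyadic ranges and separate the variables by Mellin inversion. By Cauchy--Schwarz and the large sieve, each range contributes $\ll X(\log X)^{5/2}$. This proves the first claim.

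For the second, use the explicit formula for the sum involving $\Lambda$. Its polar term, if present, cancels against that of the sum involving $\kappa^{-1}$. Since $X$ is good, Coleman's theorem shows that all zeros of height at most $X$ have real part at most $1-(\log X)^{-3/4}$. There are $\ll\log X$ of them in each unit interval of heights, and the Mellin transform of $\Phi$ decays rapidly. The claim follows.
\end{proof}

For a primitive character $\psi$ modulo $\fr$, put
$$ E_\psi(\beta)=\sum_{x\in\CO}\big(\Lambda(x)-\kappa^{-1}\big)\psi(x)\Psi(x/T)e(\beta x), $$
and let $\|E_\psi\|$ be its norm in $L^2(\CB)$.

\begin{lemma}\label{lem-E}
For good $X$ we have
$$ \sum_{\psi:\,N\fr\le X^{1/80}}\|E_\psi\|\ll X^{1/2}(\log X)^4,\qquad\sum_{\psi:\,N\fr\le R}\|E_\psi\|\ll X^{1/2}R^{-1}. $$
\end{lemma}

\begin{proof}
By duality, $\|E_\psi\|=\sum_x(\Lambda(x)-\kappa^{-1})\psi(x)g(x)$, where $g(x)=\Psi(x/T)\int_\CB\phi(\beta)e(\beta x)\,d\beta$ for some $\phi$ with $\|\phi\|_2=1$. Put $\tilde g(\tau)=\int g(x)x^{-i\tau}\,dx/Nx$. The Hecke characters satisfying \eqref{eq-hecke} with the given $\psi$ form a disjoint union of lines $\{\chi N^{i\xi}\}$, which we equip with the measure $d\xi$. Apply Poisson summation over the totally positive units, and orthogonality on the narrow class group. This gives
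$$ \|E_\psi\|=c_K\int\tilde g(\tau)P(\chi)\,d\chi $$
with a constant $c_K$ depending only on $K$. Each orbit of the units meets the support of $g$ in $\ll1$ points. So Plancherel's theorem gives $\int|\tilde g(\tau)|^2d\chi\ll\int|g|^2dx/Nx\ll X^{-1}$. Integration by parts gives $\tilde g(\tau)\ll(Q/\prod_v(1+|\tau_v|))^j$ for each fixed $j$, so the characters which are not small contribute negligibly.

Cut the lines into unit segments. From each segment containing a small character, select one for which $|P(\chi)|$ is largest. Then by Cauchy--Schwarz,
$$ \|E_\psi\|\ll X^{-1/2}\Big(\sum_{\chi\text{ selected}}|P(\chi)|^2\Big)^{1/2}+X^{-10}. $$
The characters selected for all $\psi$ together form two spaced sets. The first estimate follows from Lemma \ref{lem-characters} on bounding the $\ell^2$ norm by the $\ell^1$ norm. For the second, use $\sum|P|^2\le\max|P|\cdot\sum|P|$ and note that there are $\ll R^2$ characters $\psi$ with $N\fr\le R$.
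\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-primes}]
By Lemma \ref{lem-minor} and Proposition \ref{prop-units}(3), the part of $\Omega$ outside the major arcs contributes $\ll X^{1-\eps}$. The rest is at most
\begin{equation}\label{eq-major}
\covol(\fm)\sum_{N\fq(\gamma)\le Q}\int_\CB|G(\gamma+\beta)|^2|S(\gamma+\beta)|^2\,d\beta.
\end{equation}
If $t'$ is an independent copy of $t$, then orthogonality gives, for every $\fq$ and $\beta$,
\begin{equation}\label{eq-Gsum}
\sum_{\fq(\gamma)=\fq}|G(\gamma+\beta)|^2\le N\fq\cdot\PP(t-t'\in\fm\fq)\le N\fq\cdot p\big(\fq/(\fq,h)\big).
\end{equation}

Let $\fq=\fq(\gamma)$ and $F_\gamma(x)=1_{x\equiv b\bmod\fm}\,e(\gamma(x-b))$. For $x$ coprime to $\fm\fq$ we expand $F_\gamma(x)=\sum_\psi\wh F_\gamma(\psi)\psi(x)$ in the primitive characters with conductor $\fr\mid\fm\fq$. The function $F_\gamma$ is an average of unimodular multiples of additive characters whose conductors are divisible by $\fq$. So the standard bound for Gauss sums gives
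\begin{equation}\label{eq-gauss}
|\wh F_\gamma(\psi)|\le(N\fr)^{1/2}/\varphi(\fq).
\end{equation}
Moreover $c(\gamma)=\varphi(\fm)\wh F_\gamma(1)$ is the mean of $e(\gamma(x-b))$ over the reduced classes $x$ modulo $\fm\fq$ with $x\equiv b\bmod\fm$. Hence $c(0)=1$, and $c(\gamma)$ vanishes unless $\fq$ is squarefree and coprime to $\fm$, in which case $|c(\gamma)|=1/\varphi(\fq)$.

Put $I(\beta)=\int\Psi(x/T)e(\beta x)\,dx$. Let $\beta\in\CB$, and let $F$ be bounded and periodic modulo an ideal of norm $\ll Q$. By Poisson summation, $\sum_xF(x)\Psi(x/T)e(\beta x)$ equals the mean of $F$ times $I(\beta)/\covol(\CO)$, up to a negligible error. Indeed, every nonzero dual frequency $l$ has $Nl\gg1/Q$, and so $\prod_v(1+T|\beta_v-l_v|)\gg X/Q^2$. Using this for $F=F_\gamma$ and $F=\psi$, we obtain
$$ e(\beta b)S(\gamma+\beta)=1_{\gamma\ne0}\,\frac{c(\gamma)I(\beta)}{\covol(\fm)}+c_0\sum_\psi\wh F_\gamma(\psi)E_\psi(\beta)+\mathcal E. $$
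Here $\mathcal E\ll X^{1/10}$ accounts for the powers of primes dividing $\fm\fq$. Its contribution to \eqref{eq-major} is $o(X)$.

We have $\int|I|^2\sim Z\covol(\fm)$. By \eqref{eq-Gsum} and \eqref{eq-R}, the first term contributes at most
$$ (1+o(1))Z\sum_{\substack{1<N\fq\le Q\\(\fq,\fm)=1}}\frac{\mu^2(\fq)p(\fq)N\fq}{\varphi(\fq)^2}\le(1+o(1))Z\CR\le(\sigma_0+o(1))Z. $$
By Minkowski's inequality, the second term contributes $\ll(\sum_\psi W(\psi)^{1/2}\|E_\psi\|)^2$, where
$$ W(\psi)=\sup_\beta\sum_\gamma|\wh F_\gamma(\psi)|^2|G(\gamma+\beta)|^2\le\sum_{\substack{N\fq\le Q\\\fr\mid\fm\fq}}\frac{N\fr\,N\fq}{\varphi(\fq)^2}\,p\big(\fq/(\fq,h)\big) $$
by \eqref{eq-Gsum} and \eqref{eq-gauss}. Thus $W(\psi)\ll(\log X)^2$ for all $\psi$. If $N\fr>R$, then Proposition \ref{prop-units}(2) improves this to $W(\psi)\ll(\log X)^{2-(n-1)/10}$. As $n\ge1000$, Lemma \ref{lem-E} shows that the second term contributes $o(X)$. The triangle inequality in $L^2$ now gives the proposition.
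\end{proof}

\section{Binary Goldbach for dense sets of prime ideals}\label{sec6}

We now prove Theorem \ref{thm-main}. The order in which the parameters are chosen matters. First take $D$ large in terms of $\delta$ alone, and put $\eta=\sigma_0=e^{-D}$. Let $n_0(\delta)\ge1000$ be large enough for Proposition \ref{prop-units}. Given $K$ of degree at least $n_0(\delta)$, take $w$ large in terms of $K$ and $D$, and obtain $M$ and $\fw$ from Lemma \ref{lem-romanoff}. This $\fw$ is the ideal in the theorem.

Let $A$ satisfy the hypothesis and let $h$ be even. The case $h=0$ is trivial, so assume that $h\ne0$. Define $\fm$ and the random unit $u$ as in Section \ref{sec3}, and let $X$ be large and good.

Since $h$ is even, there is a class $b_0$ modulo $\fw$ such that $b_0$ and $b_0+h$ are both reduced. As $b$ runs over the reduced classes modulo $\fm$ above $b_0$, the class $b+h$ runs over those above $b_0+h$. Let $d(b)$ be the proportion of the primes in $\CP(\fm,b)$ of norm at most $X$ that lie in $A$. By averaging, we can find $b_1$ in a fixed set of representatives such that $b_1$ and $b_2=b_1+h$ are coprime to $\fm$ and
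\begin{equation}\label{eq-densities}
d(b_1)+d(b_2)\ge1+2\delta-o(1).
\end{equation}

Let $U_\fm$ be the group of totally positive units congruent to $1$ modulo $\fm$. Choose a smooth $\varrho$ with compact support in $(0,1)$ such that $0\le\varrho\le1$ and $\int\varrho^2\ge1-\delta/4$. By Dirichlet's unit theorem and a partition of unity, we can choose $\Psi$ so that
$$ \sum_{\zeta\in U_\fm}\Psi(\zeta x)^2=\varrho(Nx)^2\qquad(x\in(0,\infty)^n). $$
For $y\in\fm$ put $\lambda_i(y)=c_0\log N(b_i+y)$ if $b_i+y$ is a totally positive prime element with norm in $(X^{1/2},2X]$, and $\lambda_i(y)=0$ otherwise. Let $a_i(y)=\lambda_i(y)$ if $(b_i+y)\in A$, and $a_i(y)=0$ otherwise.

The totally positive generators congruent to $b_i$ of any ideal in the relevant narrow ray class form one orbit of $U_\fm$. If there are $H_\fm$ narrow ray classes modulo $\fm$, then each contains $\sim c_0X/H_\fm$ ideals and $\sim X/(H_\fm\log X)$ prime ideals of norm at most $X$. It follows that $\E_y\lambda_i=1+o(1)$ and $\E_ya_i\ge d(b_i)-\delta/4-o(1)$. By \eqref{eq-densities},
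\begin{equation}\label{eq-means}
\E_ya_1+\E_ya_2\ge1+\delta.
\end{equation}

Next put $z=X^{1/D}$ and $V=\prod_{N\fp<z,\ \fp\nmid\fm}(1-1/N\fp)$. Let $\nu_i(y)=V^{-1}$ if $b_i+y$ has no prime factor of norm below $z$, and $\nu_i(y)=0$ otherwise. Mertens' formula gives $c_0V\log X\to e^{-\gamma_0}D$. Hence $\lambda_i\le D\nu_i$, with no dependence on $K$ in the constant.

\begin{lemma}\label{lem-sieve}
The functions $\nu_1,\nu_2$ are $\sigma$-pseudorandom with $\sigma=O(e^{-D/2})$.
\end{lemma}

\begin{proof}
Fix the values of the shifts $\tau_j$ in \eqref{eq-LF}, and let $k_\fp$ be the number of distinct classes modulo $\fp$ among the $b_{i_j}+\tau_j$. By Poisson summation, if $\fd$ is coprime to $\fm$ and $N\fd\le X^{1/2}$, then every class modulo $\fd$ has mean $1/N\fd$ under $\E_y$, up to a negligible error. The primes not dividing $\fm$ have norm above $w$. By our choice of $w$ we have
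$$ \prod_{w_1\le N\fp<w_2}(1-8/N\fp)^{-1}\le2\Big(\frac{\log w_2}{\log w_1}\Big)^8\qquad(w\le w_1\le w_2). $$
Apply the fundamental lemma of the sieve \cite[Lemma 6.8]{FI}, whose proof is unchanged for prime ideals ordered by norm, in dimension $8$ and with level $X^{1/2}=z^{D/2}$. We get
$$ \E_y\prod_{j=1}^k\nu_{i_j}(y+\tau_j)=\big(1+O(e^{-D/2})\big)\mathfrak S+o(1),\qquad\mathfrak S=\prod_{\substack{N\fp<z\\\fp\nmid\fm}}\frac{1-k_\fp/N\fp}{(1-1/N\fp)^k}. $$
Each factor of $\mathfrak S$ is at least $1-O(N\fp^{-2})$, so $\mathfrak S\ge1-e^{-D}$ for large $w$. The factor is at most $1$ if $k_\fp=k$, and is always at most $1+9/N\fp$. In particular we may assume that $k\ge2$. There are at most $28$ differences $\Delta=b_{i_j}+\tau_j-b_{i_{j'}}-\tau_{j'}$ with $j<j'$. By the inequality of arithmetic and geometric means, $\mathfrak S$ is at most the average over them of
$$ \prod_{N\fp<z,\ \fp\nmid\fm,\ \fp\mid\Delta}(1+300/N\fp). $$
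Each $\Delta$ contains a copy of $t=(u-1)h$ with coefficient $\pm1$. So $\PP(\fq\mid\Delta)\le p(\fq)$ whenever $\fq$ is coprime to $\fm$. Expanding the product gives $\E\,\mathfrak S\le1+\CR$, and the lemma follows from \eqref{eq-R}.
\end{proof}

Let $f_i=\lambda_i-1$, so that $|f_i|\le D(\nu_i+1)$. The sum $S_{f_i}$ differs from the sum $S$ of Section \ref{sec5}, with $b=b_i$, only through prime powers and a bounded shift in the weight. The difference has squared $L^2$ norm $o(X)$. Proposition \ref{prop-primes} and Lemma \ref{lem-sieve} therefore supply the hypotheses of Proposition \ref{prop-transference}. We apply it to $f_2$ with the sign $+$, and then, with the indices exchanged, to $f_1$ with the sign $-$. Since $\lambda_i\le D\nu_i$, Cauchy--Schwarz gives
$$ \E_y\lambda_1(y)\big|\E_tf_2(y+t)\big|+\E_y\lambda_2(y)\big|\E_tf_1(y-t)\big|=O(D^{3/2}e^{-D/32})+o(1). $$
The implied constant is absolute, so this is at most $\delta/2$ by our choice of $D$. As $0\le a_i\le\lambda_i$, we deduce that
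\begin{align*}
\E_{y,t}\,a_1(y)a_2(y+t)&\ge\E_{y,t}\,a_1(y)\lambda_2(y+t)-\E_{y,t}\,\lambda_1(y)(\lambda_2-a_2)(y+t)\\
&\ge\E_ya_1-\E_y(\lambda_2-a_2)-\delta/2-o(1).
\end{align*}
By \eqref{eq-means} this is at least $\delta/2-o(1)$.

Hence there are a unit $u$ and an element $x=b_1+y$ such that $x$ and $x+uh=b_2+y+t$ both generate ideals in $A$ of norm greater than $X^{1/2}$. Then
$$ h=u^{-1}(x+uh)+(-u^{-1}x) $$
is a representation of the required kind. Since $X$ can be arbitrarily large, there are infinitely many of them. This proves Theorem \ref{thm-main}.

Finally, to deduce Theorem \ref{thm-global}, take $n_0=n_0(1/4)$ and $\fw=\fw(K,1/4)$. Each set $\CP(\fw,b)$ has the same relative density $\rho>0$ in $\CP$. If $\vdelta(A)\ge1-\rho/4$, then $\vdelta(A;\fw,b)\ge3/4$ for every reduced $b$, and Theorem \ref{thm-main} applies.

\end{document}
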